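# Equipotential lines of the two-dimensional Coulomb gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the level lines of the electrostatic potential of Ginibre eigenvalues have a conformally invariant scaling limit. Drawn at heights spaced by $\pi/\sqrt2$, they converge to the nested conformal loop ensemble CLE(4). The convergence holds jointly with that of the potential to the Gaussian free field, and the limiting loops are the contour lines of that field. The main step is a height gap theorem that assumes no Markov property, positive association or sign symmetry of the model.

## 1 Introduction

### 1.1 Main result

Let $G_N$ be an $N\times N$ matrix with independent complex Gaussian entries of variance $1/N$. Its eigenvalues have density proportional to $\prod_{i<j}|x_i-x_j|^2e^{-N\sum|x_i|^2}$. They form the two-dimensional Coulomb gas at inverse temperature $2$, and they fill the unit disc $\mathbb D$. Up to sign, the potential of these charges and their neutralizing background is

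$$\varphi_N(z)=\log|\det(z-G_N)|-\tfrac N2(|z|^2-1),\qquad z\in\mathbb D .$$

**Theorem 1.1.** *Let $t$ be uniform in $[0,\pi/\sqrt2]$ and independent of $G_N$. As $N\to\infty$, the curves $\{z\in\mathbb D:\varphi_N(z)\in t+\frac{\pi}{\sqrt2}\mathbb Z\}$ converge in distribution to the restriction to $\mathbb D$ of whole-plane nested CLE(4).*

The random offset only removes an unknown additive constant. Section 1.4 specifies the topology and gives a version with deterministic heights.

### 1.2 The height gap without a Markov property

Schramm and Sheffield [SS09] showed that chordal contour lines of the discrete Gaussian free field (GFF) converge to SLE(4). Their key estimate is the height gap: given the contour, the expected field approaches one constant on its left and another on its right. Its proof uses the fact that the unexplored field is again a discrete GFF. Nothing like this holds for $\varphi_N$, which is determined by its values on any open set. We recover the height gap in three steps.

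First, one can add a smooth function to the potential by moving the charges slightly. The move also changes the potential far away, and we cancel this leak exactly against a small auxiliary noise. This gives an integration by parts formula at every scale, with summable errors. It follows that limits of level set clusters have bounded boundary values.

Second, these boundary values are constant. To prove this, we graft an independent test configuration onto a cluster at a point that is typical for harmonic measure. The graft is too small to change the boundary value there, yet afterwards that value can be read off from the test.

Third, two martingale computations bound the gap between the two constants and trap the level lines on the loops of CLE(4).

### 1.3 Background and prior convergence results

Equipotential lines of random charge distributions are among the motivations given in [SS09]. Contour lines of the continuum field and local sets were constructed in [SS13]. Miller and Sheffield found the coupling of the GFF with CLE(4); see [ASW].

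Convergence of interfaces to these objects has since been proved for uniformly convex gradient models [Mi], the metric graph GFF [ALS20] and double random currents [DLQ]. It was recently obtained for real Lipschitz surfaces and Ashkin–Teller currents [OA] and for the four-state Potts model [ADHLM]. All of these are lattice models with a spatial Markov property.

Rider and Virág [RV] proved that $\varphi_N$ converges to a GFF as a distribution. There are extensions to other gases [AHM, LS, BBNY], and results on maxima and multiplicative chaos [La, LLZ, CL]. The inradius of Ginibre lemniscates is studied in [KLR]. Convergence as a distribution does not control level lines, since adding a large microscopic noise changes them completely. We know of no earlier scaling limit for the level lines of a Coulomb gas potential.

The transport computation in §3.1 is the Ward identity of [AHM, LS, BBNY]. Lemma 2.2 uses a standard multiscale induction from dependent percolation. The surgery of §3.5 is in the spirit of Aizenman and Grimmett [AG], and (4.2) is a continuum form of a formula of Lupu and Werner [LW].

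### 1.4 Precise statement of main result

Let $h$ be the GFF in $\mathbb D$ with covariance $-\frac1{2\pi}\log|z-w|$. Put $\lambda=\sqrt{\pi/8}$ and $h_N=(\varphi_N-\frac14)/\sqrt\pi$. Then $h_N\to h$ in law [RV], and $2\lambda\sqrt\pi=\pi/\sqrt2$.

A zero-boundary GFF determines a nested CLE(4), denoted $\Gamma$, which consists of its contour loops with heights in $\lambda+2\lambda\mathbb Z$. We will see that $\Gamma$ depends locally on the field, so that $\Gamma(h)$ is defined as well.

A *continuum* is a nonempty compact connected set. Let $\mathcal K$ be the space of continua in $\mathbb D$ with the Hausdorff metric. Give its closed subsets the Fell topology, that is, the topology of local Hausdorff convergence. Let $\mathcal K_N(t)$ consist of the singletons and the continua contained in $\{h_N\in t+2\lambda\mathbb Z\}$. Let $\mathcal K(\Gamma)$ consist of the singletons and the continua contained in one loop of $\Gamma$.

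**Theorem 1.2.** *There are constants $c_N\in[0,2\lambda]$ such that, for every $t\in\mathbb R$,*

$$\bigl(h_N,\mathcal K_N(c_N+t)\bigr)\longrightarrow\bigl(h,\mathcal K(\Gamma(h-t))\bigr)\quad\text{in distribution.}$$

Thus, in a suitable coupling, every arc or loop of $\Gamma$ is a limit of level lines. Conversely, every limit of connected pieces of level lines is a point or lies in a single loop. Theorem 1.1 is meant in the same topology.

### 1.5 Outline

Section 2 collects estimates on the eigenvalues and on harmonic measure. Section 3 proves the height gap, Theorem 3.8. Section 4 identifies the limit. Section 5 lists what we do not prove.

## 2 Preliminaries

### 2.1 Some notation

We fix a disc $\mathbb D_0$ with closure in $\mathbb D$ and work inside it. Constants may depend on $\mathbb D_0$. We write $X\lesssim Y$ for $X=O(Y)$, and $(f,g)_\nabla=\int\nabla f\cdot\nabla g$. The Green function of $-\Delta$ in $O$ is $G_O$, and $\omega_A(z,\cdot)$ is harmonic measure on $A$ seen from $z$.

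Squares are dyadic, and $cQ$ is the concentric dilate of $Q$. A function is *smooth at scale $r$ with amplitude $\alpha$* if its $k$th derivatives are $O_k(\alpha r^{-k})$. At each scale fix a smooth partition of unity $(\chi_Q)$, with $\chi_Q$ supported in $2Q$.

Let $e_{Q,j}$, $j\in\mathbb Z^2$, be the real Fourier modes of $3Q$, multiplied by a cutoff that equals one on $2Q$ and is supported in $2.5Q$. A function supported in $2Q$ and smooth at its scale with amplitude $\alpha$ equals $\sum_jc_je_{Q,j}$, where $|c_j|\lesssim_k\alpha(1+|j|)^{-k}$ for every $k$.

### 2.2 The Ginibre ensemble

Here, in §3.1 and in the proof of Proposition 3.4, we use *microscopic coordinates*: the plane is dilated by $R=\sqrt N$. Set

$$\sigma=\pi^{-1}1_{R\mathbb D}\,dx,\qquad \mu=\sum_i\delta_{x_i}-\sigma,\qquad \nu=2\sqrt\pi\,\mu,$$

so that $\Delta h_N=\nu$ in $R\mathbb D$. The *bulk* is a fixed disc slightly larger than $R\mathbb D_0$. Let $\chi_0$ be a cutoff, smooth at scale $R$, supported in the bulk and equal to one near $R\mathbb D_0$.

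The eigenvalues are determinantal with the projection kernel

$$K_N(x,x')=\pi^{-1}e^{-(|x|^2+|x'|^2)/2}\sum_{k<N}(x\bar x')^k/k! .$$

In the bulk, $K_N=K_\infty+O(e^{-cN})$, and $|K_\infty|^2=\pi^{-2}e^{-|x-x'|^2}$. The reproducing property then gives, for $x$ in the bulk,

$$\int_{|x-x'|>d}|K_N(x,x')|^2dx'\lesssim e^{-d^2}+e^{-cN}.\tag{2.1}$$

The variance of $\mu(g)$ is $\frac12\iint|g(x)-g(x')|^2|K_N|^2$. It is at most $N\operatorname{Lip}(g)^2$, because $\sum x_i$ has variance $N$. By [BD, Theorem 3.1], which applies to any finite rank projection kernel,

$$\|\mu(g)-\mathbf E\mu(g)\|_p\lesssim_p(\operatorname{Var}\mu(g))^{1/2}+\|g\|_\infty .\tag{2.2}$$

For a square $Q$ of side $r\in[1,R]$, let $X_Q$ be the sum of $(1+|j|)^{-10}|\mu(\chi_0e_{Q',j})|$ over $j$ and over the squares $Q'$ of side $r$ within distance $100r$ of $Q$. By (2.1) and (2.2), the moments of $X_Q$ are bounded uniformly in $Q$ and $N$. If $g$ is supported in $50Q$ and smooth at scale $r$ with amplitude one, then $|\mu(\chi_0g)|\lesssim X_Q$. Smooth kernels in two variables are likewise controlled by $X_QX_{Q'}$.

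**Lemma 2.1 (Decoupling).** *Let $U$ be a union of unit squares in the bulk, and let $V$ be at distance at least $d$ from $U$, where $1\le d\le cR$. The joint law of the eigenvalues in $U$ and in $V$ is within total variation distance*

$$O(1)\bigl(|U|+|V|\wedge N\bigr)^2\bigl(e^{-cd^2}+e^{-cN}\bigr)$$

*of the product law. In the bulk, the eigenvalues are within $O(e^{-cN})$ of a translation invariant process.*

*Proof.* Determinantal processes with kernels $0\le K\le K'\le1$ can be coupled monotonically [Go, Ly]. Their distance is therefore at most $\operatorname{tr}(K'-K)$. Taking $K'=K_\infty$ gives the second claim.

For unordered kernels, let $B$ be the positive part of $K'-K$ and put $s=1/(1+\|B\|)$. The kernel $s(K+B)$ is at most one and dominates both $sK$ and $sK'$. So the distance is $O\bigl((1+\operatorname{tr}K+\operatorname{tr}K')\|K-K'\|_1\bigr)$.

Apply this to $K_N$ on $U\cup V$ and its block diagonal part. If $W$ is the $d/2$-neighborhood of $U$, then

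$$\|1_UK_N1_V\|_1\le\|1_UK_N1_{W^c}\|_2\|K_N1_V\|_2+\|1_UK_N\|_2\|1_WK_N1_V\|_2 .$$

Now use (2.1). ∎

### 2.3 Brownian motion and sparse sets

We often use Beurling's estimate. Suppose a connected set of diameter at least $\rho$ comes within distance $r$ of a point. Then Brownian motion crosses the annulus of radii $r$ and $\rho$ around that point without hitting the set with probability $O(\sqrt{r/\rho})$.

The next lemma says that no connected set can concentrate its harmonic measure where a weakly dependent field is large.

**Lemma 2.2 (Sparse sets).** *Let $Y_Q\ge0$ be indexed by the unit squares of an $n\times n$ box, with $\mathbf EY_Q^{120}\le1$. Suppose that for $m\ge m_0$, events $E,F$ determined by the variables in two squares of side $L$ at distance at least $mL$ satisfy*

$$\mathbf P[E\cap F]\le(\mathbf P[E]\mathbf P[F])^{2/3}+e^{-m}.$$

*Fix $\epsilon>0$. There are $C=C(m_0)$ and random variables $R_n$, bounded in $L^2$ and tending to zero in $L^2$, such that*

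$$\sum_{Q:\ \operatorname{dist}(z,Q)\ge\epsilon n}\omega_A(z,Q)\,Y_Q\le C+R_n$$

*simultaneously for all $z$ and all closed sets $A$ whose components have diameter at least $\epsilon n$.*

*Proof.* Fix a large dyadic $t$. Put $M_k=(2^kt)^8$, $L_0=1$ and $L_{k+1}=M_kL_k$. A unit square is $0$-bad if $Y_Q>t$. A square $Q$ of side $L_{k+1}$ is $(k+1)$-bad if $3Q$ contains two $k$-bad squares at distance at least $\sqrt{M_k}\,L_k$.

The largest probability $p_k$ of being $k$-bad satisfies $p_0\le M_0^{-15}$ and

$$p_{k+1}\le(3M_k)^4\bigl(p_k^{4/3}+e^{-\sqrt{M_k}/10}\bigr).$$

Hence $p_k\le M_k^{-15}$ for all $k$.

Let $\mathcal B_k$ be the union of the $k$-bad squares. The set $\mathcal B_k\setminus\mathcal B_{k+1}$ is covered by discs of radius $2\sqrt{M_k}L_k$ whose centers are $L_{k+1}/2$-separated. Suppose $L_{k+1}\le\epsilon n/2$, and consider those discs that meet $A$ and a square of the sum.

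Each time Brownian motion comes within $L_{k+1}/8$ of such a center, it reaches the small disc with probability $O(M_k^{-1/4})$. With probability bounded below, it hits $A$ before getting $L_{k+1}/4$ away from the center. So these discs have total harmonic measure $O(M_k^{-1/4})=O((2^kt)^{-2})$.

Let $k_*$ be the first $k$ with $L_{k+1}>\epsilon n/2$, and let $E_t$ be the event that some square is $k_*$-bad. Then $\mathbf P[E_t]\lesssim_\epsilon M_{k_*}^{-13}$. Off $E_t$, the squares of the sum with $Y_Q>t$ have harmonic measure $O(t^{-2})$. Sum over dyadic $t$, and take $R_n=\sum_t2t\,1_{E_t}$. For each $t$ we have $k_*\to\infty$ as $n\to\infty$, so $R_n\to0$ in $L^2$. ∎

## 3 The height gap

### 3.1 Moving the charges

Let $f$ be smooth and supported where $\chi_0=1$. Identifying vectors with complex numbers, put

$$\psi=-\tfrac{\sqrt\pi}2\nabla f,\qquad k(x,x')=\frac{\psi(x)-\psi(x')}{x-x'},\qquad \partial_\psi=\sum_i\psi(x_i)\cdot\nabla_{x_i}.$$

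Since $\int\sigma(dx')/(x-x')=\bar x$ in $R\mathbb D$, integration by parts gives

$$\int\operatorname{Re}k(x,x')\,\sigma(dx')=\psi(x)\cdot x+\sqrt\pi f(x).\tag{3.1}$$

In the same way,

$$\partial_\psi h_N=f+\Lambda_f,\qquad \Lambda_f(z)=\pi^{-1/2}\mu\bigl(\psi\cdot\nabla\log|\cdot-z|\bigr).\tag{3.2}$$

We call $\Lambda_f$ the *leak*. Differentiating the density shows that $\mathbf E[\partial_\psi F+FW_f]=0$ for smooth $F$, where

$$W_f=\sum_i\operatorname{div}\psi(x_i)+\sum_{i\ne j}\operatorname{Re}k(x_i,x_j)-2\sum_i\psi(x_i)\cdot x_i .$$

Substitute $\sum\delta_{x_i}=\sigma+\mu$, and use (3.1) and $\sigma(\psi\cdot x)=\sqrt\pi\,\sigma(f)$. The result is

$$W_f=\nu(f)+\mathcal A_f,\qquad \mathcal A_f=\mu(\operatorname{div}\psi)+\iint_{x\ne x'}\operatorname{Re}k\,d\mu\,d\mu .\tag{3.3}$$

For $Q$ of side $r$ and dyadic $\rho\in[r,R]$, let $Q^\rho$ be the square of side $\rho$ containing $Q$.

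**Lemma 3.1 (Small error).** *There are variables $Y_Q\ge0$ with uniformly bounded moments such that, for $f=e_{Q,j}$,*

$$|\mathcal A_f|\lesssim(1+|j|)^C\sum_{\rho\ge r}(r\rho)^{-1/8}\,Y_{Q^\rho}.\tag{3.4}$$

*Except at the largest scale, $Y_Q$ depends only on the eigenvalues within distance $O(r)$ of $Q$.*

*Proof.* All bounds below depend polynomially on $j$, so we suppress $j$. We have $|k|\lesssim r^{-2}$ and $|\mu(\operatorname{div}\psi)|\lesssim r^{-2}X_Q$.

Write $\mu=\chi_0\mu+(1-\chi_0)\mu$. The second part enters through the function

$$x\mapsto\int\frac{1-\chi_0(x')}{x-x'}\,\mu(dx'),$$

which is holomorphic near $R\mathbb D_0$. Its mean is $O(1)$, since $\mathbf E\mu$ has total variation $O(R)$. By (2.2), its fluctuation is $O(1/R)$. So it contributes $O(r^{-1}X_Q(1+X_*/R))$, where $X_*$ has bounded moments and is assigned to the largest scale.

For the first part, cut $k$ smoothly into pieces with $|x-x'|\asymp\rho$, keeping all distances below $\rho_0=r^{1/5}$ in one piece.

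* A piece with $\rho>r$ is $O((r\rho)^{-1}X_QX_{Q^\rho})$.
* A piece with $\rho_0<\rho\le r$ is $O(r^{-2}\sum X_{Q'}^2)$, summed over $O(r^2/\rho^2)$ squares of side $\rho$. Its $L^p$ norm is $O(\rho^{-2})$.
* The remaining piece has mean $O(e^{-cN})$. Indeed, off the diagonal $\mathbf E[\mu\otimes\mu]=-\pi^{-2}e^{-|x-x'|^2}+O(e^{-cN})$, while $\int k(x+v,x)\,dx=0$ for every $v\neq0$. This piece is a sum of $O(r^2/\rho_0^2)$ local terms, each with $L^p$ norm $O(r^{-2}\rho_0^4)$. By Lemma 2.1, they split into boundedly many families that are independent up to an error smaller than any power of $r$. So its $L^p$ norm is $O(r^{-1}\rho_0^3)$.

The last two items total $O(r^{-2/5})$ in $L^p$. Finally, use $X_QX_{Q^\rho}\le X_Q^2+X_{Q^\rho}^2$. ∎

To cancel the leak we add noise. Let $\xi_{Q,j}$ be independent, with density $p(x)\propto e^{-1/(1-x^2)}$ on $(-1,1)$. Then $(p'/p)(\xi_{Q,j})$ has all moments. Put

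$$\xi=c_0\sum_{Q,j}r_Q^{-1/4}(1+|j|)^{-3}\,\xi_{Q,j}\,e_{Q,j},\qquad y=y^\eta=h_N+\eta\,\xi .$$

Here $Q$ ranges over squares of side $r_Q\in[1,R]$, and $c_0$ is chosen so that $|\xi|\le1$. The noise is uniformly continuous, and it tends to zero as a distribution in the original coordinates.

**Lemma 3.2 (Local moves).** *Let $\eta>0$ and $f=e_{Q,j}$. There is a vector field $\partial$ on the space of eigenvalues and noise variables such that, in $R\mathbb D$,*

$$\partial y=f+\zeta\Lambda_f ,$$

*where $\zeta$ is a cutoff supported in $3Q$. Let $\Theta$ be any bounded function of $y|_{R\mathbb D\setminus3Q}$, and let $F$ be a bounded smooth function of finitely many averages $y(g_i)$, with bounded gradient. Then*

$$\mathbf E\bigl[\Theta\,(F\nu(f)+\partial F)\bigr]=\mathbf E[\Theta F\mathcal E],$$

*where $\mathcal E$ satisfies (3.4) with a constant depending on $\eta$. The variables $Y_Q$ now depend also on the noise near $Q$.*

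*Proof.* Take $\zeta=1$ on $2.75Q$. In $R\mathbb D$, the function $(1-\zeta)\Lambda_f$ is a sum over dyadic $\rho\ge r$ of $O(1)$ functions for each $\rho$. Each is supported near $Q^\rho$ and is smooth at scale $\rho$ with amplitude $O((r\rho)^{-1}X_Q)$, up to a power of $1+|j|$.

Expand these functions in the $e_{Q',j'}$. They are cancelled exactly by moving $\xi_{Q',j'}$ at a speed $O(\eta^{-1}r^{-1}\rho^{-3/4}X_Q(1+|j'|)^{-10})$. Let $\partial$ be $\partial_\psi$ plus this motion.

The speeds depend only on the eigenvalues. Integration by parts therefore adds to $W_f$ the sum of the speeds times $(p'/p)(\xi_{Q',j'})$, and this sum obeys (3.4). If $\Theta$ is a smooth function of averages of $y$ outside $3Q$, then $\partial\Theta=0$ and the identity follows. A monotone class argument extends it to all bounded $\Theta$. ∎

### 3.2 Subsequential limits

Return to the original coordinates. For each $\eta\in\{0,1,\frac12,\frac13,\dots\}$, each sign and each $f$ in a countable dense set of continuous functions, consider the closed set

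$$\{(\gamma,u)\in\mathcal K\times\mathbb R:\ \pm(y^\eta+f-u)\ge0\text{ on }\gamma\}.$$

Let $Z_N$ be the collection of these sets. It takes values in a compact metrizable space. Pass to a subsequence and a coupling in which $(h_N,Z_N)\to(h,Z)$ almost surely.

Call $\gamma$ *positive for $y+f$* if it is a limit of continua on which $y+f\ge-o(1)$. Define *negative* similarly. These notions are determined by $Z$ for every continuous $f$. We write $Z+f$ for the data of the shifted fields, and $Z|_U$ for the data concerning continua in $U$.

The following properties are inherited from finite $N$.

* A positive continuum that leaves an open set has a positive subcontinuum running from any of its points in that set to the boundary.
* Two positive continua that cross each other have a positive union.
* A rectangle is crossed by a positive continuum in one direction or by a negative one in the other.
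* If $f'>f$, a continuum positive for $y+f$ cannot cross one that is negative for $y+f'$.

**Proposition 3.3 (Shifts and locality).**

(i) *For $f\in C_c^\infty(\mathbb D)$, the law of $(h+f,Z+f)$ has density $\exp((h,f)_\nabla-\frac12\|f\|_\nabla^2)$ with respect to that of $(h,Z)$.*

(ii) *If $U,V\Subset\mathbb D$ have disjoint closures, then $Z|_U$ and $Z|_V$ are conditionally independent given $h$. The conditional law of $Z|_U$ depends only on $h$ in an arbitrarily small neighborhood of $\overline U$. This dependence commutes with translations and with the addition of constants.*

*Proof.* (i) Move every eigenvalue by $T=\mathrm{id}+\psi/N$, and let $h_N'$ be the new potential. Then

$$\sqrt\pi\,\bigl(h_N'(Tz)-h_N(z)\bigr)=\sum_i\log\Bigl|1+\frac{k(z,x_i)}N\Bigr|-\frac N2\bigl(|Tz|^2-|z|^2\bigr).$$

By the circular law and (3.1), this tends in probability to $\sqrt\pi f(z)$, locally uniformly. The map $T$ moves points by $o(1)$ even in microscopic units, so $\xi\circ T-\xi\to0$ uniformly. In the limit, then, $T$ adds $f$ to $(h,Z)$.

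The logarithm of the Jacobian times the ratio of densities is $W_f$ plus a second order term. That term converges to a constant by the circular law. By Lemma 3.1, $W_f=-(h_N,f)_\nabla+o(1)$ in probability. The same expansion for $T^{-1}$ shows that the two laws are mutually contiguous. Hence the limiting density has mean one, which identifies the constant.

(ii) Let $\chi$ be a cutoff equal to one near $\overline U$. Put $h^\chi=\frac1{2\pi}\log|\cdot|*(\chi\Delta h)$, and let $Z^\chi$ be the restriction to $U$ of $Z-(h-h^\chi)$.

The function $h-h^\chi$ is harmonic near $\overline U$, and the noise at large microscopic scales is uniformly small. So $\mathfrak D=(\chi\Delta h,Z^\chi)$ is a limit of functions of the eigenvalues in $\operatorname{supp}\chi$ and of the nearby noise. Define $\mathfrak D'$ from $V$ using a disjoint cutoff. By Lemma 2.1, $\mathfrak D$ and $\mathfrak D'$ are independent and their laws are translation invariant. Adding $f$ to $(h,Z)$ turns $\mathfrak D$ into a pair $\mathfrak D^f$ that depends on $f$ only through $\chi\Delta f$.

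For smooth $g$ on $\mathbb C$, let $\nu(g)$ now denote the Gaussian limit of the centered linear statistic. These variables determine $h$. Write $g=-f+g'$, where $f\in C_c^\infty(\mathbb D)$ and $g'$ vanishes near both cutoffs. By Lemma 2.1, $\nu(g')$ is independent of $(\mathfrak D,\mathfrak D')$. So (i) gives, for bounded $\Psi$ and $\Psi'$,

$$\frac{\mathbf E[\Psi(\mathfrak D)\Psi'(\mathfrak D')e^{\nu(g)}]}{\mathbf Ee^{\nu(g)}}=\mathbf E\Psi(\mathfrak D^f)\;\mathbf E\Psi'(\mathfrak D'^f).$$

Such transforms determine conditional expectations given a Gaussian field. The transform of $\Psi$ depends only on $\Delta g$ on $\operatorname{supp}\chi$, so $\mathbf E[\Psi\mid\nu]$ is a function of $\Delta h$ near $\operatorname{supp}\chi$. The same holds for $\Psi'$.

These two functions are independent, so the transform of their product is the product of their transforms. Hence $\mathbf E[\Psi\Psi'\mid\nu]=\mathbf E[\Psi\mid\nu]\,\mathbf E[\Psi'\mid\nu]$. Since $Z|_U=Z^\chi+(h-h^\chi)$, (ii) follows. ∎

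Part (ii) lets us attach $Z$ to any field whose law is locally equivalent to that of $h$, such as a GFF with harmonic mean in a subdomain. Almost sure statements about compact subsets hold for all these fields.

Let $S\subset D$ be finite unions of closed squares, and let $f$ be smooth. The *positive cluster* of $y+f$ with *seed* $S$ and *domain* $D$ is the union $A$ of $S$ and all positive continua in $D$ that meet $S$. Negative clusters are defined similarly.

A cluster is a *stopping set*: for open $V$, the event $A\subset V$, and $A$ on that event, are determined by $(h,Z)|_V$. Unions of clusters with one another or with deterministic sets are also stopping sets. By (ii) and the Markov property of $h$, stopping sets are local sets in the sense of [SS13].

Let $\mathcal F_A$ be generated by $A$ and by $(h,Z)$ in arbitrarily small neighborhoods of $A$. Given $\mathcal F_A$, the field off $A$ is a harmonic function $\Phi_A$ plus a zero-boundary GFF. Here the complement of the ambient domain, usually $\mathbb D_0$, is always added to $A$.

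We need two standard facts. For a disc $U$,

$$\Phi_{A\cup U^c}-\Phi_A\to0\ \text{ at the points of }A\cap U\tag{3.5}$$

[SS13, Lemma 3.11]. For stopping sets $A\subset A'$ and a test function $g$, put $\Delta=G_{A^c}(g,g)-G_{A'^c}(g,g)$. Computing the conditional Laplace transform of $h(g)$ in two ways gives

$$\mathbf E\bigl[e^{\theta(\Phi_{A'}-\Phi_A)(g)-\theta^2\Delta/2}\bigm|\mathcal F_A\bigr]=1 .\tag{3.6}$$

### 3.3 A priori estimates

Until §4.3 we fix $\eta>0$. For a disc $U$ and $u\in\mathbb R$, put

$$\|h-u\|_Q=|Q|^{-1}\sum_j(1+|j|)^{-10}|(h-u)(e_{Q,j})|,\qquad \Xi=\sum_{k\ge0}2^{-k}\max_Q\|h-u\|_Q .$$

The maximum is over the squares of side about $2^{-k}\operatorname{rad}(U)/100$ that meet $0.9U$. The moments of $\Xi$ are controlled by those of the average of $h-u$ on $U$, uniformly in the size of $U$.

**Proposition 3.4 (Bounded boundary values).** *There is $K=K(\eta)$ with the following property. Let $A$ be a positive cluster of $y+f$, and let $U$ be a disc that meets $A$ but contains no component of it. Write $\Phi=\Phi_{A\cup U^c}$ and $\Xi_A=\mathbf E[\Xi\mid\mathcal F_{A\cup U^c}]$. Let $q(z)$ be the probability that Brownian motion from $z$ leaves $0.7U$ before hitting $A$. Almost surely, for $z\in\frac12U\setminus A$:*

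(i) *if $\overline U\cap S=\emptyset$ and $f\le-u$ on $U$, then $\Phi(z)\ge u-K-Cq(z)\Xi_A$;*

(ii) *if $\overline U\subset\operatorname{int}D$ and $f\ge-u$ on $U$, then $\Phi(z)\le u+K+Cq(z)\Xi_A$.*

*The mirror statements hold for negative clusters.*

Taking conditional expectations gives the same bounds for $\Phi_A$, with $\mathbf E[\Xi\mid\mathcal F_A]$ in place of $\Xi_A$.

*Proof.* We prove (i). Thicken $S$ and $D$ by $\epsilon_N$. Let $A_N$ be the thickened seed together with the components of $\{y+f\ge-\epsilon_N\}$, in the thickened domain, that meet it. If $\epsilon_N\to0$ slowly enough, then $A_N\to A$ in probability.

On $A_N\cap U$ we have $h_N\ge u-\eta-o(1)$. In case (ii), one has instead $h_N\le u+\eta+o(1)$ on $\partial A_N\cap U$, and the rest of the proof is the same.

Use microscopic coordinates. Let $g$ be a radial macroscopic bump of mass one centered at $z$, and restrict to the event that $A_N$ is at macroscopic distance from its support. Put $v=G_{U\setminus A_N}g$, and let $\omega$ be harmonic measure from $g$. Let $\chi$ be a cutoff equal to one on $0.8U$ and supported in $0.9U$. Green's formula gives

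$$(h_N-u)(g)+\nu(\chi v)+\mathcal C(v)=\int\chi\,(h_N-u)\,d\omega\ \ge-\eta-o(1),\tag{3.7}$$

where $\mathcal C(v)=(h_N-u)(-2\nabla\chi\cdot\nabla v-v\Delta\chi)$.

Let $\theta_r$ be the indicator of $\{\operatorname{dist}(\cdot,A_N)\ge1000r\}$, mollified at scale $r$. For $Q$ of side $r$, put $v_Q=\chi_Q(\theta_r-\theta_{2r})v$. By Beurling's estimate, $v_Q$ is smooth at scale $r$ with amplitude $O(\omega(CQ))$ whenever $r$ is small compared with the distance from $A_N$ to $\operatorname{supp}g$. It vanishes unless $A_N$ avoids $5Q$, and then $A_N$ is determined by $y$ outside $3Q$. So the coefficients of $\chi v_Q$ in the $e_{Q,j}$ can serve as $\Theta$ in Lemma 3.2.

Let $F=F_1(A_N)F_2(y(g_1),\dots,y(g_n))\ge0$. Here the $g_i$ are macroscopic test functions, $F_1$ is continuous and enforces the restriction above, and $F_2$ is as in Lemma 3.2. By (3.2),

$$|\partial F_2|\lesssim_F(1+|j|)^C(r/R)^2(1+X_Q).$$

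Apply Lemma 3.2 to every $Q$ with $1\le r<\delta R$. In the remaining unit layer around $A_N$, bound $|\nu(\chi(1-\theta_1)v)|$ by the sum of $O(\omega(CQ))$ times one plus the number of eigenvalues in $Q$. Collecting the terms of (3.4) according to $\rho$, we obtain

$$\bigl|\mathbf E[F\,\nu(\chi(1-\theta_{\delta R})v)]\bigr|\lesssim_\eta\mathbf E\Bigl[F\sum_\rho\rho^{-1/8}\sum_{r_Q=\rho}\omega(CQ)Y_Q\Bigr]+O_F(\delta^2).$$

Lemma 2.2 applies at each scale $\rho$, its hypothesis being supplied by Lemma 2.1. The macroscopic values of $\rho$ contribute $o(1)$. So the right side is at most $C_\eta\mathbf EF+o(1)+O_F(\delta^2)$, where $C_\eta$ does not depend on $A$, $U$ or $g$.

For the commutator,

$$|\mathcal C(v_Q)|\lesssim(\sup_{2Q}v)\,\frac r{\operatorname{rad}U}\,\|h_N-u\|_Q .\tag{3.8}$$

Summing over the scales above $r$, (2.2) shows that $\|h_N-u\|_Q$ has all $L^p$ norms $O(1+\log(R/r))$. So the squares with $r<\delta R$ contribute $O(\delta^{1/2})$ in mean. The unit layer contributes $o(1)$, after moving the derivative from $v$ to $h_N$.

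Let $N\to\infty$ in (3.7) and return to the original coordinates. With $K=C_\eta+\eta$, we get

$$\mathbf E\bigl[F\bigl((h-u)(g)+(\Delta h)(\chi\theta_\delta v)+\mathcal C(\theta_\delta v)\bigr)\bigr]\ge-K\,\mathbf EF-o_\delta(1).$$

Write $h=\Phi+h^0$ in $U\setminus A$. The terms containing $h^0$ would cancel exactly if $\theta_\delta$ were replaced by one. They therefore tend to zero in $L^2$ as $\delta\to0$, because $(1-\theta_\delta)\chi v$ has energy $O(\sum\omega(CQ)^2)=O(\delta^{1/2})$.

The terms containing $\Phi$ converge to $\Phi(z)-u$ plus the commutator of $\Phi$. This limit is a function of $(A,h)$, and $F$ is arbitrary, so the limit is at least $-K$ almost surely. At each scale, the values $\sup_{2Q}v$ over the squares meeting $\operatorname{supp}\nabla\chi$ sum to $O(q(z))$. By (3.8), the commutator of $\Phi$ is thus $O(q(z)\Xi_A)$. ∎

### 3.4 Nets and pivotal squares

A *net of mesh $r$* in a region is a family of continua crossing each $r\times3r$ and $3r\times r$ grid rectangle of the region the long way. A positive net is glued to every positive continuum of diameter larger than $10r$ that passes through it. A negative net at a strictly lower level blocks such continua.

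**Lemma 3.5 (Nets).** *Let $Q$ have side $s$, and let $h_Q$ be the average of $h$ on it. Fix $\epsilon>0$. With probability tending to one as $K'\to\infty$, uniformly in $Q$, the square contains nets of mesh $\epsilon s$ that are positive for $y-h_Q+K'$ and negative for $y-h_Q-K'$.*

*Proof.* By Proposition 3.3(ii), we may normalize $h$ to have mean zero on a circle of radius $5s$ around $Q$. By duality and symmetry, it suffices to show that continua of diameter $\epsilon s$ positive for $y-u$ are unlikely when $u$ is large.

Such a continuum meets one of a bounded number of squares $Q'$ of side $\epsilon's$, and it leaves the concentric disc $U$ of radius $\epsilon s/4$. Take the cluster whose seed surrounds $U$ and whose domain omits the interior of $Q'$. If it reaches $Q'$, then $q\lesssim\sqrt{\epsilon'/\epsilon}$ at the center $z$ of $Q'$.

For small $\epsilon'$, Proposition 3.4(i) then gives $\Phi(z)\ge u/2-K-\Xi_A$, with $\Xi_A$ computed at level zero. Both $\Phi(z)$ and $\Xi_A$ have second moments bounded in terms of $\epsilon$ and $\epsilon'$. Apply Chebyshev's inequality. ∎

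**Lemma 3.6 (Pivotal bumps).** *Let $E$ be an event that is decreasing under shifts of $Z$, and let $\vartheta\ge0$ be a smooth bump. Put*

$$d_E(\vartheta)=-\tfrac d{dt}\mathbf P[Z+t\vartheta\in E]\big|_{t=0}=-\mathbf E[1_E\,(h,\vartheta)_\nabla].$$

*This quantity is linear and increasing in $\vartheta$, and*

$$\mathbf P\bigl[Z\in E,\ Z+K'\vartheta\notin E,\ |(h,\vartheta)_\nabla|\le T\bigr]\le C(K',T,\|\vartheta\|_\nabla)\,d_E(\vartheta).$$

*Moreover, fix $u$ and compact sets $D,D_1,D_2$. Almost surely, if some continuum in $D$ joining $D_1$ to $D_2$ is positive for $y-u$, then some such continuum is positive for $y-u'$ with $u'>u$.*

*Proof.* By Proposition 3.3(i), the Gaussian $t=(h,\vartheta)_\nabla/\|\vartheta\|_\nabla^2$ is independent of $(h-t\vartheta,Z-t\vartheta)$. Given this pair, $E$ says that $t$ is below a threshold $t_*$. So $d_E(\vartheta)$ is the expectation of the density of $t$ evaluated at $t_*$. On the displayed event $t_*$ is bounded, which gives the inequality.

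For the last claim take $\vartheta=1$ on $D$. The highest level at which a connection exists is $t$ plus an independent variable, so it has no finite atoms. ∎

The last claim holds also for $\eta=0$ and for negative continua.

**Lemma 3.7 (Typical squares).** *Let $A$ be a cluster, and let $U_0$ be a compact set not containing $z_0$. For squares of side $s$, let $Y_Q\ge0$ be translates of a function of $(h,Z)|_{100Q}$ that is unchanged when a constant is added. Then*

$$\limsup_{s\to0}\ \mathbf E\sum_{Q\cap U_0\ne\emptyset}\omega_A(z_0,9Q)\,Y_Q\lesssim\sup_s\|Y_Q\|_{120}.$$

*Proof.* The restrictions of $h$ modulo constants to two far apart squares have maximal correlation at most $1/2$. Nelson's inequality [Ne] then gives $\mathbf E[FF']\le\|F\|_{3/2}\|F'\|_{3/2}$ for functions of these restrictions. Apply this to conditional probabilities given $h$, using Proposition 3.3(ii). This verifies the hypothesis of Lemma 2.2. ∎

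### 3.5 Boundary values of a cluster

**Theorem 3.8 (Height gap).** *There are constants $a,b\in[-K,K]$, depending only on $\eta$ and the subsequence, with the following property. If $A$ is a positive cluster of $y+f$, then almost surely $\Phi_A(z)\to a-f(x)$ as $z\to x$, for every $x\in A\cap\operatorname{int}(D\setminus S)$. For negative clusters the same holds with $b$.*

By (3.5), the conclusion holds in any ambient domain.

*Proof.* We treat positive clusters. By Proposition 3.3(i), we may take $f=0$.

Let $\beta$ be an independent Brownian motion from a fixed point $z_0$. If $\beta$ hits $A$ in $\operatorname{int}(D\setminus S)$, then $\Phi_A(\beta_t)$ converges to a limit $m\in[-K,K]$, by Proposition 3.4 and martingale convergence. It suffices to show that $m$ equals a constant that does not depend on $(S,D,z_0)$. Local boundedness, optional stopping and Beurling's estimate then give convergence at every point.

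Let $s$ be small and dyadic. Let $\tau$ be the first time at which $\operatorname{dist}(\beta,A)=s$, and put $w=\beta_\tau$. We work on the event $w\in U_0$, where $U_0\subset\operatorname{int}(D\setminus S)$ is compact and avoids $z_0$. On this event $\Phi_A(w)-m\to0$ in probability as $s\to0$.

Fix $\epsilon>0$. We will construct a variable $T$ that is nearly independent of $\Phi_A(w)$, has a law that does not depend on $(S,D,z_0)$, and satisfies

$$\mathbf P\bigl[w\in U_0,\ |T-\Phi_A(w)|>6\epsilon\bigr]=O(\epsilon)+o(1).\tag{3.9}$$

The parameters $K_0,\delta,\kappa,K_1,K_2,M,M',K_3$ are chosen in this order, and none depends on $s$.

**Step 1: the test.** Let $\mathsf B$ be a disc of radius $s/10$. In this step we use coordinates centered at $\mathsf B$ with unit $s/128$. Put $\Sigma=[-4,4]^2$ and $B_0=\{|z|<2\}$. The *standard field* is a zero-boundary GFF in $\mathsf B$ plus the ramp $-K_0\operatorname{Re}z$, with $Z$ attached.

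Choose $K_0$ so that, with probability $1-\epsilon$, the square $\Sigma$ has a strictly positive net of mesh $1/100$ in $\{\operatorname{Re}z\le-\frac14\}$ and a strictly negative one in $\{\operatorname{Re}z\ge\frac14\}$. For $t\in[3,4]$, let $A_t$ be the positive cluster with domain $\Sigma$ and C-shaped seed

$$S_t=\{z\in\Sigma:\ |\operatorname{Im}z|\ge t\ \text{ or }\ \operatorname{Re}z\le-t\}.$$

Let $z_i=i\delta$ run over $[-\frac12,\frac12]$, where $\delta$ is fixed in Step 5. Let $g_i$ be a radial bump of mass one and radius $\delta$ at $z_i$. The quantity

$$\sum_i\Bigl(1_{\{\operatorname{dist}(z_i,A_t)>2\delta\}}+G_{B_0\setminus A_t}(g_i,g_i)\Bigr)\tag{3.10}$$

is bounded and monotone in $t$. By the pigeonhole principle there are $\kappa>0$ and $t=t(s)$ such that its increment from $t-\kappa$ to $t$ is as small as we like, with probability $1-\epsilon$.

Let $I$ be the largest $i$ with $\operatorname{dist}(z_i,A_t)\le3\delta$. When the nets are present, $I$ exists and $\operatorname{dist}(z_i,A_t)>2\delta$ for all $i\ge I$. Define

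$$T=\Phi_{A_t\cup B_0^c}(z_I),$$

and let $\mu_s$ be its law. By translation invariance, $\mu_s$ does not depend on the position of $\mathsf B$.

**Step 2: the surgery.** Let $x\in A$ be nearest to $w$. Center $\mathsf B$ at a fine grid point next to the midpoint of $[x,w]$. Let $H$ be the harmonic extension into $\mathsf B$ of the field outside it.

If $\sup_{0.9\mathsf B}|H|\le K_1$, approximate $H$ by a harmonic function $\tilde H$ from a fixed finite list. Let $f_1$ be supported in $\mathsf B$ and equal to $-K_0\operatorname{Re}z-\tilde H$ near $\Sigma$. Condition on $\beta[0,\tau]$ and on everything outside $\mathsf B$, which includes $A$ and $\Phi_A$. If the list is fine enough, the law of $(h+f_1,Z+f_1)$ near $\Sigma$ is then within $\epsilon$ of the standard one. We define $A_t$ and $T$ from this field. So $T$ is conditionally within $\epsilon$ of $\mu_s$ in total variation.

Now put

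$$f=f_1+K_2f_+-K_3f_- .$$

Here $f_\pm$ are smooth, take values in $[0,1]$, have disjoint supports, and satisfy the following.

* The function $f_+$ equals one on $B(x,s/20)$, on a tube from there to the left side of $\Sigma$, and on the $\kappa/2$-neighborhood of $S_t$. It is supported in $B(x,0.8s)$. Inside $\Sigma$ it is supported in $S_{t-\kappa}$.
* The function $f_-$ equals one at the points of $B(w,M's)$ at distance at least $0.9s$ from $A$, and on a corridor from $w$ to the midpoint of the right side of $\Sigma$. It vanishes near $A$. Inside $\Sigma$ it is supported in $\{\operatorname{Re}z\ge3,\ |\operatorname{Im}z|\le1\}$.

There is room around $\Sigma$ to route the tube and the corridor disjointly. We draw all shapes on a fine grid. Then, up to scaling and translation, $f$ belongs to a finite list of *patterns*.

Let $A'$ be the positive cluster of $y+f$ with seed $S$ and domain $D$. Since $f\ge0$ near $A$, we have $A\subset A'$.

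**Step 3: the good event.** We require the events of Step 1 and the four conditions below. Each fails with probability $O(\epsilon)+o(1)$.

(a) *The disc $B(w,3s)$ has nets of both signs, of mesh $\kappa s/10^4$, at bounded distance from the local average of $h$. Also $\sup_{0.9\mathsf B}|H|\le K_1$.*

The nets exist by Lemmas 3.5 and 3.7. They force the local average to be bounded. If it were very negative, the negative net would block $A$. If it were very positive, the positive net would belong to $A$ and meet $B(w,s)$. The bound on $H$ then follows from Lemma 3.7. Choose $K_2$ so that $y+f$ has a positive net where $f_+=1$.

(b) *Let $Q\subset Q'$ be the squares of sides $s$ and $Ms$ containing $w$, and let $t'$ be the entrance time of $\beta$ into $3Q'$. Then $A'$ avoids $\beta[0,t']$.*

Let $\vartheta_Q$ be a bump equal to one on $7Q$. We have $f\le K_4\vartheta_Q$, where $K_4$ depends only on $K_0,K_1,K_2$. By Lemma 3.7, we may assume $|(h,\vartheta_Q)_\nabla|\le T_0$ for a constant $T_0$.

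For fixed $Q'$, let $E$ be the decreasing event that the cluster avoids $\beta[0,t']$. If (b) fails, then $K_4\vartheta_Q$ is pivotal for $E$. Given the field and $\beta[0,t']$, the event $w\in Q$ has probability $O(M^{-1/2})$ by Beurling's estimate.

Let $\vartheta'$ be a bump, smooth at scale $Ms$ and supported in $3Q'$, with $\sum_{Q\subset Q'}\vartheta_Q\lesssim\vartheta'$. By Lemma 3.6, the failure probability is at most

$$C(K_4,T_0)\,M^{-1/2}\sum_{Q'}d_E(\vartheta').$$

The event $E\cap\{A\cap3Q'=\emptyset\}$ is invariant under shifts by $\vartheta'$, so it contributes nothing to $d_E(\vartheta')$. Hence

$$\sum_{Q'}d_E(\vartheta')\lesssim\mathbf E\sum_{Q'}\omega_A(z_0,9Q')\,|(h,\vartheta')_\nabla|\lesssim1,$$

by Lemma 3.7. Now take $M$ large.

(c) *The path $\beta[t',\tau]$ stays in $B(w,M's/2)$, and $y+f$ has a strictly negative net of mesh $s/10^5$ where $f_-=1$. Also $|(h,\tilde f)_\nabla|$ is bounded by a constant for every pattern $\tilde f$ at this position.*

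Choose $M'$ by Beurling's estimate. Then choose $K_3$ and the last constant by Lemmas 3.5 and 3.7.

(d) *The Hausdorff distance from $A'$ to $A$ is $o(1)$.*

Apply Lemma 3.6 to the event that the cluster avoids a fixed square. The pivotal probabilities of the bumps $K_4\vartheta_Q$, with $|(h,\vartheta_Q)_\nabla|\le T_0$, have bounded sum over all $Q$. Given the field, $w\in Q$ has probability $O(s^{1/2})$.

On the good event, $A'$ avoids $\beta[0,\tau]$ by (b) and (c). It also avoids the corridor, and the real axis of the test to the right of $\frac12$. Moreover,

$$A_t\cap B_0\subset A'\cap B_0\subset A_{t-\kappa}.\tag{3.11}$$

For the first inclusion, the raised net joins $A$ to every long positive continuum starting in $S_t$. Such continua avoid the support of $f_-$, because of the negative net of the test.

For the second inclusion, follow a continuum of $A'$ backwards from $B_0$ until it leaves $\Sigma\setminus S_{t-\kappa}$. In this region $f\le f_1$. The negative net of the test blocks the right side, so the continuum reaches $S_{t-\kappa}$.

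**Step 4: the surgery does not change the boundary value.** After time $\tau$, force $\beta$ to follow the corridor and the real axis to $z_I$. Force it next to make a small loop around $z_I$, and then a loop around $B(z_I,4\delta)$. This has conditional probability at least some $p>0$ independent of $s$.

By (3.10) and (3.11), the forced path avoids $A'$ until the small loop is complete, and it hits $A'$ during the second loop.

Call $(h+f,Z+f,\beta)$ the *output*. For each pattern and position, Proposition 3.3(i) and (c) bound the density of the output. The position is determined, up to boundedly many choices, by the point where $\beta$ hits $A'$. Hence, for every event $\mathcal E$,

$$\mathbf P[\text{good},\ \text{forced},\ \text{output}\in\mathcal E]\le C\,\mathbf P[\mathcal E],\tag{3.12}$$

with $C$ independent of $s$.

Let $\Phi'$ and $m'$ be the harmonic function and the boundary value for the output. The variable $m$ is a measurable function of $(h,A,\beta)$. By Lusin's theorem, it is uniformly continuous on a compact set of probability arbitrarily close to one. The output is within $o(1)$ of the input, by (d) and because $f\to0$ in $L^2$. So (3.12) shows that $|m'-m|\le\epsilon$ outside an event of probability $o(1)$.

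In the same way, (3.12) transfers two further properties to the output. First, $\Phi'$ is within $\epsilon$ of $m'$ along $\beta$ after time $\tau$. By the maximum principle it is then within $\epsilon$ of $m'$ at $z_I$. Second, $|\Phi'|\le K+1$ in $B_0\setminus A'$, by Proposition 3.4 applied in fixed discs.

The quantities $\Phi'(z_I)$ and $\Phi_A(w)$ do not depend on $\beta$ after time $\tau$. Dividing by $p$, we conclude that

$$|\Phi'(z_I)-\Phi_A(w)|\le4\epsilon$$

on the good event, outside probability $o(1)$.

**Step 5: comparison with the test.** Let $\Phi''$ be the harmonic function of $h+f$ for the set $A'\cup B_0^c$. By (3.5), $\Phi''-\Phi'$ vanishes on $A'\cap B_0$. By Proposition 3.4, it is $O(K+1+\Xi_{A'})$ in $\frac12B_0$.

In $B_0$ the shift $f=f_1$ is harmonic and $h+f$ is nearly standard. So $\Xi_{A'}$ is bounded in probability in terms of $K_0$ alone. Beurling's estimate gives

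$$|\Phi''(z_I)-\Phi'(z_I)|\lesssim\delta^{1/2}(K+1+\Xi_{A'}).$$

We choose $\delta$ so that this is at most $\epsilon$ with conditional probability $1-O(\epsilon)$.

Finally, apply (3.6) to each $g_i$ and the stopping sets $A_t\cup B_0^c\subset A'\cup A_t\cup B_0^c$. By (3.10) and (3.11), $\Delta$ is as small as we like on the good event. So $|\Phi''(z_I)-T|\le\epsilon$ outside probability $O(\epsilon)$. This proves (3.9).

Suppose that two different values $m_1,m_2$ lie in the support of $m$, possibly for different $(S,D,z_0)$. Fix small disjoint intervals around them, and take $\epsilon$ much smaller than their lengths and their probabilities. By (3.9) and Step 2, $\mu_s$ gives mass greater than $1/2$ to each of two disjoint intervals. This is a contradiction. ∎

## 4 Recognizing the loops

### 4.1 Barriers

We first show that a boundary with values below $a$ repels positive continua. Let $O\subset\mathbb D_0$ be simply connected, and identify it conformally with the unit disc.

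**Lemma 4.1 (Barriers).** *Let the field be a zero-boundary GFF in $O$ plus a bounded harmonic function $\mathfrak m$. Let $I$ be a closed boundary arc, and let $W$ be a neighborhood of $I$ on which $\mathfrak m\le a-\delta$ for some $\delta>0$. Almost surely, $I$ has a neighborhood that is avoided by every continuum in $O$ that is positive for $y$ and meets $O\setminus W$. The same holds for negative continua if $\mathfrak m\ge b+\delta$ on $W$.*

*Proof.* We may assume that $I$ is short. Choose a smaller neighborhood $W_1$ of $I$, bounded by a circular arc orthogonal to the unit circle.

Exhaust $O$ by finite unions of squares $D_n$. Let $f_n\le0$ vanish on $D_{n-1}$ and equal $-2K$ near $\partial D_n$. Let $A_n$ be the positive cluster of $y+f_n$ with domain $D_n$, and with a seed that contains $D_n\setminus W$ and stays away from $W_1$.

By Theorem 3.8, and by Proposition 3.4(i) near $\partial D_n$, the boundary values of $\Phi_{A_n}$ on $A_n\cap\overline{W_1}$ are at least $a$. Cover $\partial W_1\cap O$ by small Whitney discs $U_k$, with boundedly many at each dyadic distance from the circle. Proposition 3.4(i) gives $\Phi_{A_n}-\mathfrak m\ge-\Xi_k$ on $U_k\setminus A_n$, where $\mathbf E\Xi_k=O(1)$.

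Let $\omega_n(z)$ be the probability of hitting $A_n$ before leaving $W_1$. By the maximum principle, in $W_1\setminus A_n$,

$$\Phi_{A_n}-\mathfrak m\ \ge\ \delta\,\omega_n-\sum_k\Xi_k\,\omega_{\partial W_1}(\cdot,U_k).\tag{4.1}$$

Both sides vanish on the part of the unit circle in $W_1$. Integrate their inward normal derivatives over an arc slightly larger than $I$. The left side has mean zero, and the sum has mean $O(\sum_j2^{-j})$. So the flux of $\omega_n$ has mean $O(1/\delta)$, uniformly in $n$.

Suppose a positive continuum from $O\setminus W$ comes within $\epsilon$ of $I$. It then lies in $A_n$ for large $n$, and each dyadic scale between $\epsilon$ and a fixed constant contributes a positive constant to the flux. This event therefore has probability $O(1/(\delta\log(1/\epsilon)))$. ∎

### 4.2 The size of the gap

**Proposition 4.2.** $b-a\le2\lambda$.

*Proof.* Suppose not. Choose $\kappa>0$ such that $a'=a+\kappa$ and $b'=b-\kappa$ satisfy $g:=b'-a'>2\lambda$. Call a continuum *high* if it is positive for $y-\kappa$, and *low* if it is negative for $y+\kappa$. A high and a low continuum cannot cross.

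Take a disc $O$ whose boundary is divided into equal arcs $I_1,\dots,I_4$. Give the GFF boundary values $b'+\epsilon$ on $I_1\cup I_3$ and $a'-\epsilon$ on $I_2\cup I_4$. Let $J_j$ be a closed arc inside $I_j$. We will show that a high continuum joins small neighborhoods of $J_1$ and $J_3$ with probability greater than $1/2$.

For $j=1,3$, let $\varrho_j$ be $g/t$ times arc length on the arc parallel to $J_j$ at distance $t$, slightly smoothed. As $t\to0$, the potential $G_O\varrho_j$ tends to $g\,\omega(\cdot,J_j)$. After multiplying $\varrho_j$ by $1-o(1)$, the maximum principle gives $G_O\varrho_j\le g\,\omega(\cdot,I_j)$. Put

$$f=G_O(\varrho_1+\varrho_3),\qquad \mathfrak m=a'-\epsilon'-\epsilon\,\omega(\cdot,I_2\cup I_4).$$

The mean of our field dominates $\mathfrak m+f$. By monotonicity, it suffices to consider a GFF with mean $\mathfrak m$, shifted by $f$.

Take as seed a thin collar near $\partial O$ together with a small neighborhood of $\operatorname{supp}\varrho_1$. Raise the shifted field by a further $2K$ very close to the seed, and let $A$ be the resulting high cluster. By Theorem 3.8, and by Proposition 3.4(ii) near the seed, $\Phi_A+f$ has boundary values at most $a'$ inside the collar.

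Suppose $A$ misses $\operatorname{supp}\varrho_3$, and put $\Delta=G_O(\varrho_3,\varrho_3)-G_{O\setminus A}(\varrho_3,\varrho_3)$. The harmonic extension of $f$ from $A$ is $f-G_{O\setminus A}\varrho_3$. Therefore

$$(\Phi_A-\mathfrak m)(\varrho_3)\le(a'-\mathfrak m)(\varrho_3)-G_O(\varrho_1,\varrho_3)-\Delta .$$

Now (3.6) with $\theta=-2$ gives

$$\mathbf P[A\cap\operatorname{supp}\varrho_3=\emptyset]\le\exp\bigl(-2G_O(\varrho_1,\varrho_3)+2(a'-\mathfrak m)(\varrho_3)\bigr).\tag{4.2}$$

As the collar shrinks, Lemma 4.1 shows that a connection to $\operatorname{supp}\varrho_3$ comes from near $\operatorname{supp}\varrho_1$, with probability tending to one.

As $t\to0$, the term $G_O(\varrho_1,\varrho_3)$ tends to $g^2$ times the integral of the boundary Poisson kernel over $J_1\times J_3$. Over $I_1\times I_3$ this integral equals $\pi^{-1}\log2$. The other term in (4.2) is $O(\epsilon)+O(\epsilon'/t)$, with constants depending on $J_3$.

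Choose the $J_j$ close to the $I_j$, then $\epsilon$, then $t$, then $\epsilon'$. The right side of (4.2) becomes arbitrarily close to

$$\exp\bigl(-2g^2\pi^{-1}\log2\bigr)=2^{-(g/2\lambda)^2}<\tfrac12 .$$

Symmetrically, a low continuum joins small neighborhoods of $J_2$ and $J_4$ with probability greater than $1/2$. So both continua exist with probability bounded below as $t\to0$. By Lemma 4.1, with probability tending to one the high continuum stays away from $J_2\cup J_4$ and the low one stays away from $J_1\cup J_3$. They then cross, which is impossible. ∎

### 4.3 Convergence to CLE(4)

We recall the coupling of $\Gamma$ with a zero-boundary GFF in a disc $D$ [SW, ASW, APP, ALS23].

* The loops are simple, disjoint from each other and from $\partial D$, and determined by the field. Only finitely many exceed any given diameter.
* Given the first $n$ generations, the field inside each loop of generation $n$ is a zero-boundary GFF plus a constant in $2\lambda\mathbb Z$, its *value*. The disc $D$ has value zero. Values change by $\pm2\lambda$ from one generation to the next. The *height* of a loop is the mean of its value and that of its parent.
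* Let $O$ be $D$ or the interior of a loop, and let $\alpha$ be a simple arc in $O$ with one or both ends on $\partial O$. Remove $\alpha$ and the closed interiors of the next-generation loops that meet it. Given these loops, the field in each remaining component is a zero-boundary GFF plus the value of $O$.

Call all these domains *basic*, letting $\alpha$ range over a countable dense family. They are simply connected.

*Proof of Theorem 1.2.* We first remove the noise. Put

$$a_0=\sup_\eta\,(a_\eta-\eta),\qquad b_0=\inf_\eta\,(b_\eta+\eta).$$

By Proposition 4.2, there is a real $c$ with $a_0\ge c-\lambda$ and $b_0\le c+\lambda$. Call a continuum *$u$-positive* or *$u$-negative* if it is so for $y^0-u=h_N-u$. We consider levels $u$ with $u+c\in\lambda+2\lambda\mathbb Z$.

Attach $Z$ to a zero-boundary GFF in a disc $D\subset\mathbb D_0$. The following holds almost surely.

> $(*)$ If a basic domain $O$ has value at most $u+c-\lambda$, no $u$-positive continuum meets both $O$ and the complement of $\overline O$. If its value is at least $u+c+\lambda$, the same holds for $u$-negative continua.

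Indeed, by Lemma 3.6 such a continuum could be replaced by a $u'$-positive one with $u'>u$. The latter is positive for $y^\eta-u'+\eta$. For a suitable $\eta$, the value of $O$ is less than $a_\eta+u'-\eta$, and this contradicts Lemma 4.1. Note that every basic domain falls under one of the two cases of $(*)$.

**Claim 1.** *A nondegenerate continuum $\gamma$ that is both $u$-positive and $u$-negative lies in one loop.*

Suppose $x\in\gamma$ lies on no loop. We find a basic domain that contains $x$ but whose closure does not contain $\gamma$, contradicting $(*)$.

If infinitely many loops surround $x$, take the interior of a small one. Otherwise, let $O$ be the interior of the last loop surrounding $x$, or $D$ if there is none. Take an arc $\alpha$ in $O$ that separates $x$ from another point of $\gamma\cap O$. By local finiteness, $x$ lies in one of the components remaining after the exploration along $\alpha$. This component has the required property.

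So $\gamma$ is covered by countably many disjoint loops. By Sierpiński's theorem, a continuum is not a countable disjoint union of two or more nonempty closed sets. Hence $\gamma$ lies in one loop.

**Claim 2.** *No $u$-positive or $u$-negative continuum meets both sides of a loop $\ell$ of height $u+c$.*

Assume, by symmetry, that the interior of $\ell$ has value $u+c+\lambda$. Then $(*)$ excludes $u$-negative continua.

Let $\gamma$ be $u$-positive and meet the interior of $\ell$. The parent domain $O$ has value $u+c-\lambda$, so $\gamma\subset\overline O$ by $(*)$. Choose disjoint arcs $\alpha,\alpha'$ in $O$ that both meet $\ell$. By $(*)$, $\gamma$ avoids the components remaining after the exploration along either arc.

Hence $\gamma$ lies in the union of $\partial O$ and the closed interiors of the finitely many loops that meet both arcs. These closed sets are disjoint, so $\gamma$ stays in the closed interior of $\ell$. This proves Claim 2.

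By Claim 2 and duality, every arc of a loop of height $u+c$ is both $u$-positive and $u$-negative. Together with Claim 1, this shows that $\mathcal K(\Gamma)$ and the heights can be read locally from $Z$. Since $\Gamma$ is a function of the field, Proposition 3.3(ii) shows that it is a local function of the field. So $\Gamma(h)$ is defined, and both claims hold for $h$ on compact subsets of $\mathbb D$.

Let $t_N\to\lambda-c$, and return to the coupling of §3.2. A nondegenerate limit of members of $\mathcal K_N(t_N)$ comes from bounded levels, by Lemma 3.5. By Claim 1 it belongs to $\mathcal K(\Gamma(h))$.

Conversely, surround an arc or a loop of $\Gamma(h)$ by a thin quadrilateral or annulus, and let $u_N\to u$ be the corresponding levels. By Claim 2, for large $N$ neither $\{h_N\ge u_N\}$ nor $\{h_N\le u_N\}$ crosses this region the short way. So $\{h_N=u_N\}$ separates its two long sides, and it contains a continuum following the arc or the loop.

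Therefore $\mathcal K_N(t_N)\to\mathcal K(\Gamma(h))$. Since Proposition 3.3(ii) allows constants to be added, the same argument gives

$$\mathcal K_N(t_N+t)\to\mathcal K(\Gamma(h-t))\quad\text{almost surely, for each }t .\tag{4.3}$$

Choose $c_N\in[0,2\lambda]$ to minimize, up to $1/N$, the Prokhorov distance between the laws of $(h_N,\mathcal K_N(c_N))$ and $(h,\mathcal K(\Gamma(h)))$. Every subsequence has a further subsequence along which (4.3) holds, so this distance tends to zero.

Along such a subsequence we may also assume $c_N\to\lambda-c+d$. Then (4.3) forces $\Gamma(h-d)=\Gamma(h)$ almost surely. By local absolute continuity, $\Gamma(h-t-d)=\Gamma(h-t)$ almost surely for each $t$. Another application of (4.3) proves the theorem. ∎

*Proof of Theorem 1.1.* The constants $c_N$ and $\frac14$ are absorbed by the uniform offset. So the limit is $\Gamma(h-t)$, with $t$ uniform modulo $2\lambda$.

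By Theorem 1.2, $\Gamma$ depends only on the field modulo $2\lambda$. By scaling, it is the same local function of the field in discs of every size. Modulo $2\lambda$, the zero-boundary GFF in a disc of radius tending to infinity converges to $h-t$ in total variation on compact subsets of $\mathbb D$. Its nested CLE(4) converges to whole-plane nested CLE(4) [KW]. ∎

## 5 Other gases and stronger topologies

We have not shown that $c_N$ converges. Our topology also does not count multiplicities. It does not exclude that several level lines, or several passages of one line, collapse onto the same loop, so uniform convergence of parameterized curves remains open.

The determinantal structure was used only in §2.2 and Lemma 3.1. Once Propositions 3.3 and 3.4 are known, the rest of the proof makes no reference to the charges. For the gas at other temperatures, the main missing input is a substitute for Lemma 2.1.
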